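# Positive entropy and randomization for linear cellular automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pivato and Yassawi proved that nontrivial linear cellular automata on $\mathbb F_p^{\mathbb Z^D}$ drive harmonically mixing measures to Haar measure in density. We show that, for stationary measures, positive entropy and a sharp ergodicity condition suffice. No decay of correlations or of Fourier coefficients is needed. Under the same hypotheses almost every individual orbit is equidistributed, also along polynomial and prime times. We extend the convergence of measures to linear automata over all finite abelian groups and, for nondegenerate mixing measures, to all soliton-free abelian automata.

## 1. Introduction

Let $A$ be a finite abelian group, $D\ge1$, $X=A^{\mathbb Z^D}$, and $(\sigma^vx)_j=x_{j+v}$. An *abelian cellular automaton* is a continuous endomorphism $F$ of $X$ commuting with the shifts. It is *linear* if $F=\sum_s c_s\sigma^s$ with integer coefficients. It is *soliton-free* if no nonzero finitely supported $x$ satisfies $Fx=0$ or $F^nx=\sigma^vx$ with $n\ge1$.

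We write characters additively. Let $M$ be the group of continuous homomorphisms $X\to\mathbb R/\mathbb Z$, and put
$$e(\chi)=e^{2\pi i\chi},\qquad \hat\mu(\chi)=\int e(\chi)\,d\mu,\qquad T\chi=\chi\circ F .$$
We say that $F$ **randomizes** the probability measure $\mu$ if, for every $\chi\neq0$,
$$\lim_{N\to\infty}\ \sup_{n_0\ge 0}\ \frac1N\sum_{n_0\le n<n_0+N}|\hat\mu(T^n\chi)|=0 .$$
By the usual diagonal argument, this implies that $F^n\mu$ tends to Haar measure along a set of times of density one.

### Previous results

The subject began with Miyamoto [13] and Lind [11]; see also [5]. A measure is *harmonically mixing* if $\hat\mu(\chi)\to0$ as the number of sites in the support of $\chi$ tends to infinity. Pivato and Yassawi [15] proved convergence in density for such measures under every nontrivial linear automaton over $\mathbb F_p$, and treated further alphabets in [16]. The strongest later results known to me are the following.

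* **More automata.** Hellouin de Menibus, Salo and Theyssier [6] showed that an abelian automaton gives convergence in density for all harmonically mixing measures exactly when it is soliton-free. They work with $D=1$ and note that the results extend to all $D$. Kapustin and Radamovich [10] apply this to Clifford dynamics.
* **More measures.** Pivato and Yassawi [17] treated locally free Markov random fields. For "dispersive" automata they also treated *dispersion mixing* measures, for which $\hat\mu(\chi)$ is small whenever the support of $\chi$ has many well separated pieces. For $1+\sigma$ they gave a necessary and sufficient condition, itself a Fourier decay condition.
* **Rigidity.** Positive entropy and suitable ergodicity force a measure invariant under both $F$ and the shift to be Haar [9, 4, 18]; see [20] for recent work. These theorems do not directly give convergence, because limits of averages of $F^n\mu$ are not known in advance to be ergodic.

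Polynomial times are studied in the recent preprint [22]. Its treatment of linear automata also appears to use harmonic mixing; its full text was not available to me.

### New results

Entropy always refers to the shift action.

**Theorem 1.** *Let $A=\mathbb F_p$ and $F=\sum_{s\in S}c_s\sigma^s$, with $|S|\ge2$ and all $c_s\ne0$. Let $\Lambda$ be the subgroup of $\mathbb Z^D$ generated by $S-S$. Let $\mu$ be shift-invariant, of positive entropy, and ergodic under the shifts in $p\Lambda$.*

**(a)** *$F$ randomizes $\mu$. More precisely, for $\chi\ne0$ and $\varepsilon>0$, the set $\{n:|\hat\mu(T^n\chi)|>\varepsilon\}$ is contained in periodic sets of arbitrarily small density.*

**(b)** *For $\mu$-almost every $x$, the orbit $(F^nx)$ is equidistributed for Haar measure. So is $(F^{t_m}x)_m$, where $t_m$ is the $m$-th prime, or $t_m=P(m)$ for a nonconstant integer polynomial with $P(\mathbb N)\subset\mathbb N$.*

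**(c)** *The ergodicity hypothesis is sharp. Every ergodic $\mathbb Z^D$-system of positive entropy on which $p\Lambda$ is not ergodic has a positive-entropy factor on $\mathbb F_p^{\mathbb Z^D}$ whose iterates do not tend to Haar measure, even in Cesàro mean.*

For $F=1+\sigma$ the hypothesis is just that $\mu$ has positive entropy and $\sigma^p$ is ergodic. Part (b) is a characteristic $p$ analogue of Host's theorem on normal numbers [8].

**Theorem 2.** *Let $A$ be any finite abelian group and let $F=\sum c_s\sigma^s$ be linear. For each prime $p$ dividing $|A|$, assume that $S_p=\{s:p\nmid c_s\}$ has at least two elements, and let $\Lambda_p$ be generated by $S_p-S_p$. Let $\mu$ be shift-invariant. Suppose that for every character $\chi$ of prime order $p$, the process $(\chi\circ\sigma^j)_j$ has positive entropy and is ergodic under $p\Lambda_p$. Then $F$ randomizes $\mu$.*

*In particular, a measure of completely positive entropy is randomized by $F$ if and only if it is not carried by a coset of a proper closed subgroup of $X$.*

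Let $\prec$ be the lexicographic order. Call $\mu$ *nondegenerate* if, for every nonzero character $\alpha$ of $A$, the variable $\alpha(x_0)$ is not almost surely a function of $(x_j)_{j\prec0}$. For $A=\mathbb F_p$ this means positive entropy.

**Theorem 3.** *Every soliton-free abelian cellular automaton, over any finite abelian group and in any dimension, randomizes every shift-invariant, mixing, nondegenerate measure.*

Here mixing is ordinary two-fold mixing, with no rate.

These theorems imply the convergence theorems of [15] and [6]. Indeed, the Bernoulli measure with marginal $\frac12\delta_0+\frac12\,\mathrm{uniform}$ has $\hat\mu(\chi)=2^{-|\operatorname{supp}\chi|}$. Randomizing it forces $|\operatorname{supp}T^n\chi|\to\infty$ in density, which gives convergence for all harmonically mixing measures, stationary or not.

The improvement is strict. Fix an irrational $\vartheta$ and a uniformly random $\omega\in\mathbb R/\mathbb Z$. Put $x_j=0$ if $\omega+j\vartheta\in[0,\frac12)$, and choose the other $x_j\in\mathbb F_p$ independently and uniformly. This measure is totally ergodic with positive entropy, so Theorem 1 applies. But $\hat\mu(\chi)\ge\frac14$ for every $\chi$ supported in the infinite set $\{j:j\vartheta\in[0,\frac14]\bmod 1\}$. So it is neither harmonically mixing nor dispersion mixing.

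### Method

The entropy per site of a process sampled on $p^k\mathbb Z^D$ increases with $k$ and is bounded. Its increments control the dependence between the cosets of the next lattice, and the Frobenius identity makes $F^{p^k}$ add these nearly independent cosets together. This forces the conditional law of a symbol to become uniform or deterministic. Summability of the increments lets ergodicity exclude the second case.

The uniform-or-deterministic dichotomy is inspired by polarization [1, 19] and by entropy growth under convolution [12]. The use of martingale differences for pointwise equidistribution follows [7].

## 2. Entropy along sublattices

The group $M$ is a finitely generated module over $R=\mathbb Z[u_1^{\pm1},\dots,u_D^{\pm1}]$, with $u^v\chi=\chi\circ\sigma^v$. For $g\in R$ and an integer $q$, write $g(u^q)=g(u_1^q,\dots,u_D^q)$. Let $B_N=\{0,\dots,N-1\}^D$.

From now on $\prec$ may be the lexicographic order or its reverse. The *leading term* of $g\in R$ is the term with the $\prec$-largest exponent. A nonzero character is a finite sum $\sum_v\alpha_v(x_v)$; its *leading position* is the largest $v$ with $\alpha_v\neq0$.

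In this section $A$ is a $p$-group and $\mu$ is shift-invariant. Let $Y$ be a finite tuple of characters, viewed as a random variable. Let $\mathcal P_q(Y)$ be the $\sigma$-algebra generated by the $u^{qj}Y$ with $j\prec0$. The standard formula for entropy in terms of the past [3] reads
$$h_q(Y):=\lim_{N\to\infty} N^{-D}H\big((u^{qj}Y)_{j\in B_N}\big)=H(Y\mid\mathcal P_q(Y)).\tag{1}$$
The first expression shows that $h_q(Z)\le h_q(Y)$ if $Z$ is a function of finitely many $u^{qj}Y$. The second shows that $h_q(Y)\le h_{qQ}(Y)$ for all integers $Q\geq1$.

For a character $\xi$ and a $\sigma$-algebra $\mathcal G$, define the *bias*
$$\beta(\xi\mid\mathcal G)=\max_{p\nmid c}\big|\mathbb E[e(c\xi)\mid\mathcal G]\big|,\qquad \beta_q(\xi)=\beta(\xi\mid\mathcal P_q(\xi)).$$
These are functions $X\to[0,1]$, and $\beta(\xi\mid\mathcal G)=1$ almost everywhere only if $\xi$ is $\mathcal G$-measurable. For $p\nmid c$ we have $\beta_q(cu^v\xi)=\beta_q(\xi)\circ\sigma^v$. If $\mathcal G\subset\mathcal G'$, then
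$$\beta(\xi\mid\mathcal G)\le\mathbb E[\beta(\xi\mid\mathcal G')\mid\mathcal G],\tag{2}$$
$$\|\beta(\xi\mid\mathcal G)-\beta(\xi\mid\mathcal G')\|_2^2\le2\big(H(\xi\mid\mathcal G)-H(\xi\mid\mathcal G')\big).\tag{3}$$
Inequality (2) is Jensen's inequality; in particular $|\hat\mu(\xi)|\le\int\beta_q(\xi)\,d\mu$. For (3), the entropy difference is the mean Kullback–Leibler divergence between the two conditional laws, and Pinsker's inequality gives $\|\pi-\pi'\|_{\ell^1}^2\le2\,\mathrm{KL}(\pi\|\pi')$.

**Lemma 4.** *Let the leading term of $g\in R$ be a constant prime to $p$, and let $Z=g(u^q)Y$. Then*
$$h_q(Z)=H(Z\mid\mathcal P_q(Y))=h_q(Y).$$
*If $Y$ is a single character, then also $\beta_q(Z)=\beta(Z\mid\mathcal P_q(Y))=\beta_q(Y)$ almost everywhere.*

*Proof.* Let $c$ be the leading term. Then $\mathcal P_q(Z)\subset\mathcal P_q(Y)$, and $Z-cY$ is $\mathcal P_q(Y)$-measurable. Hence
$$h_q(Y)\ge h_q(Z)\ge H(Z\mid\mathcal P_q(Y))=h_q(Y),$$
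and $\beta(Z\mid\mathcal P_q(Y))=\beta_q(Y)$. The remaining equality follows from (3). ∎

**Lemma 5.** *Let $S\subset\mathbb Z^D$ have distinct residues modulo $Q$. For $s\in S$, let $\eta_s$ be an integer combination of components of the tuples $u^{qs+qQj}Y$, $j\in\mathbb Z^D$. Put*
$$\mathcal P=\bigvee_s\mathcal P_{qQ}(\eta_s),\qquad \Delta=Q^D\big(h_{qQ}(Y)-h_q(Y)\big).$$
*Then there is a function $\rho\ge0$ with $\|\rho\|_2^2\le2\Delta$ such that*
$$\beta\Big(\sum_s\eta_s\,\Big|\,\mathcal P\Big)\le\prod_s\beta_{qQ}(\eta_s)+\rho.\tag{4}$$
*Consequently,*
$$\int\beta_{qQ}\Big(\sum_s\eta_s\Big)d\mu\le\int\prod_s\beta_{qQ}(\eta_s)\,d\mu+\sqrt{2\Delta}.\tag{5}$$

*Proof.* Adding terms $\eta_s=0$, we may assume that $S$ is a complete residue system. Let $Z_s=(u^{qs+qQj}Y)_{j\in B_N}$. The sets $S+QB_N$ and $B_{QN}$ differ in $O(N^{D-1})$ points, so
$$\sum_sH(Z_s)-H((Z_s)_s)=(\Delta+o(1))N^D.$$
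The left side is the divergence of the joint law from the product of its marginals. It cannot increase when each $Z_s$ is replaced by a function of $Z_s$. All but $O(N^{D-1})$ of the $u^{qQj}\eta_s$, $j\in B_N$, are functions of $Z_s$. Therefore
$$\sum_sh_{qQ}(\eta_s)-h_{qQ}((\eta_s)_s)\le\Delta .$$

Let $\pi$ be the conditional law of $(\eta_s)_s$ given $\mathcal P$, and $\pi_s$ that of $\eta_s$ given $\mathcal P_{qQ}(\eta_s)$. Each $\pi_s$ is $\mathcal P$-measurable, so by (1) the left side of the last inequality equals $\int\mathrm{KL}(\pi\|\bigotimes_s\pi_s)\,d\mu$. Pinsker's inequality gives (4) with $\rho=\|\pi-\bigotimes_s\pi_s\|_{\ell^1}$. Finally, (5) follows from (2), since $\mathcal P_{qQ}(\sum_s\eta_s)\subset\mathcal P$. ∎

## 3. A zero–one lemma

**Lemma 6.** *Let $U$ be an invertible measure-preserving map of a probability space $(\Omega,\mathbb P)$, let $Q\ge2$ be an integer, and let $b_k:\Omega\to[0,1]$ be measurable. Suppose that*
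$$\gamma_k=\|b_{k+1}-b_k\|_2^2+\|b_k\,(1-b_k\circ U^{Q^k})\|_2^2$$
*is summable. Then $b_k$ converges in $L^1$ to an indicator function $1_E$, and*
$$\lim_{k\to\infty}\ \sup_{v\in Q^k\mathbb Z}\|1_E\circ U^v-1_E\|_1=0 .$$

*Proof.* For $0<\varepsilon\le\frac13$, Chebyshev's inequality gives
$$\mathbb P\big(b_k>\varepsilon,\ b_k\circ U^{Q^k}\le1-\varepsilon\big)\le\varepsilon^{-4}\gamma_k.\tag{6}$$
Since $U$ preserves $\mathbb P$,
$$\mathbb P(\varepsilon<b_k\le1-\varepsilon)=\mathbb P(b_k>\varepsilon)-\mathbb P(b_k\circ U^{Q^k}>1-\varepsilon)\le\varepsilon^{-4}\gamma_k.\tag{7}$$

Let $\phi_k$ be the indicator of $\{b_k>\frac13\}$. By (6),
$$\|\phi_k\circ U^{Q^k}-\phi_k\|_1=2\,\mathbb P(\phi_k=1,\ \phi_k\circ U^{Q^k}=0)\le162\gamma_k .$$
Where $\phi_k\neq\phi_{k+1}$, either one of $b_k,b_{k+1}$ lies in $(\frac13,\frac23]$, or they differ by more than $\frac13$. So (7) gives $\|\phi_{k+1}-\phi_k\|_1\le90\gamma_k+81\gamma_{k+1}$. Hence
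$$\tau_k=\|\phi_{k+1}-\phi_k\|_1+Q\,\|\phi_k\circ U^{Q^k}-\phi_k\|_1$$
is summable, and $\phi_k$ converges in $L^1$ to some $1_E$. By (7), $\|b_k-\phi_k\|_1\le\varepsilon+\varepsilon^{-4}\gamma_k$ for every $\varepsilon\le\frac13$, so $b_k\to1_E$ as well.

Let $v\in Q^k\mathbb Z$; by symmetry we may take $v\ge0$. Write $v=\sum_{l\ge k}d_lQ^l$ in base $Q$, and put $v_l=\sum_{k\le i<l}d_iQ^i$. Then
$$\|\phi_{l+1}\circ U^{v_{l+1}}-\phi_l\circ U^{v_l}\|_1=\|\phi_{l+1}\circ U^{d_lQ^l}-\phi_l\|_1\le\tau_l .$$
Summing over $l\geq k$ gives $\|1_E\circ U^v-\phi_k\|_1\le\sum_{l\ge k}\tau_l$. Comparing with $v=0$, we get $\|1_E\circ U^v-1_E\|_1\le2\sum_{l\ge k}\tau_l$. ∎

## 4. Proof of Theorem 1

First, $\mu$ is ergodic under every $p^k\Lambda$. Otherwise, decompose the $p^k\Lambda$-invariant functions under the finite group $\Lambda/p^k\Lambda$. Since $\Lambda$ is ergodic, we obtain a $\Lambda$-eigenfunction of modulus one whose eigenvalue is nontrivial of $p$-power order. A suitable power of it has an eigenvalue of order $p$, so it is nonconstant and $p\Lambda$-invariant. This is a contradiction.

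Choose $\prec$, lexicographic or reversed, so that $w=\max S\succ0$. Put $S'=S-w$, which contains $0$ and generates $\Lambda$. Then $T=u^wg$, where $g=\sum_{s\in S'}c_{s+w}u^s$ has a constant leading term. Fix a power $Q$ of $p$ modulo which the elements of $S'$ are distinct, and put $q_k=Q^k$.

Fix $\chi\ne0$ and let $W_n=g^n\chi$, so that $T^n\chi=u^{nw}W_n$. Every nonzero character is a nonzero polynomial multiple of $x\mapsto x_0/p$. So by Lemma 4, $h_1(\chi)$ is the entropy of $\mu$, which is positive. Define
$$a_k(n)=h_{q_k}(W_n),\qquad b_k(n,x)=\beta_{q_k}(W_n)(x).$$
The Frobenius identity gives
$$W_{n+q_k}=g(u^{q_k})W_n.\tag{8}$$
By Lemma 4, $a_k$ and $b_k$ depend on $n$ only modulo $q_k$. We regard them as functions on $\Omega=\mathbb Z_p\times X$, where $\mathbb Z_p$ denotes the $p$-adic integers. Give $\Omega$ the product of Haar measure and $\mu$, and let shifts act on the second coordinate.

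**Proposition 7.** *$b_k\to0$ in $L^1(\Omega)$.*

*Proof.* Let $\delta_k=\int(a_{k+1}-a_k)\,dn$. Then $\delta_k\ge0$ and $\sum_k\delta_k\le\log p$. By (3),
$$\|b_{k+1}-b_k\|_2^2\le2\delta_k.\tag{9}$$

Fix $k$. For $0\le n<q_{k+1}$, apply Lemma 5 with $Y=W_n$, $q=q_k$, and $\eta_s=c_{s+w}u^{q_ks}W_n$ for $s\in S'$. By (8), the sum of the $\eta_s$ is $Z=W_{n+q_k}$. Since every $s\in S'$ satisfies $s\preceq0$, the $\sigma$-algebra $\mathcal P$ of that lemma satisfies
$$\mathcal P_{q_{k+1}}(Z)\subset\mathcal P\subset\mathcal P_{q_k}(W_n).$$
Put $b'(n,\cdot)=\beta(Z\mid\mathcal P)$, and view $b'$ as a function on $\Omega$ through $n\bmod q_{k+1}$.

By Lemma 4, conditionally on $\mathcal P_{q_k}(W_n)$ the character $Z$ has entropy $a_k(n)$ and bias $b_k(n,\cdot)$. Also $H(Z\mid\mathcal P)\le a_{k+1}(n+q_k)$. So (3) and translation invariance of $dn$ give
$$\|b'-b_k\|_2^2\le2\int\big(a_{k+1}(n+q_k)-a_k(n)\big)\,dn=2\delta_k.\tag{10}$$
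Fix $s\in S'\setminus\{0\}$. Keeping only the factors indexed by $0$ and $s$ in (4), we get
$$b'\le b_{k+1}\cdot(b_{k+1}\circ\sigma^{q_ks})+\rho,\qquad\|\rho\|_2^2\le2Q^D\delta_k .$$
Together with (9) and (10), this yields
$$\|b_k\,(1-b_k\circ\sigma^{q_ks})\|_2\le(3+Q^{D/2})\sqrt{2\delta_k}.$$

Thus Lemma 6 applies with $U=\sigma^s$ for every $s\in S'\setminus\{0\}$. We obtain $b_k\to1_E$ in $L^1$. Since $S'$ generates $\Lambda$, the triangle inequality gives
$$\sup_{v\in q_k\Lambda}\|1_E\circ\sigma^v-1_E\|_1\longrightarrow0 .$$
For each $k$, the averages of $1_E\circ\sigma^v$ over large boxes in $q_k\Lambda$ converge to $\int1_E(n,x)\,d\mu(x)$, by the mean ergodic theorem. Hence $1_E$ is almost everywhere a function of $n$ alone.

On the other hand, (2) and Lemma 4 give, for all $n$ and $k$,
$$\int b_k(n,x)\,d\mu(x)\le\int\beta_1(W_n)\,d\mu=\int\beta_1(\chi)\,d\mu<1,$$
where the last inequality holds because $h_1(\chi)>0$. Therefore $1_E=0$. ∎

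**Proof of (a).** We have $|\hat\mu(T^n\chi)|\le\int b_k(n,x)\,d\mu(x)$. The right side is $q_k$-periodic in $n$, and its mean $\|b_k\|_1$ tends to $0$. Markov's inequality finishes the proof. ∎

**Proof of (b).** We use two facts about the sequences $(t_m)$ in the statement, which include $t_m=m$ and are eventually strictly increasing.

* In every measure-preserving system, the ergodic averages of a bounded function along $(t_m)$ converge almost everywhere (Birkhoff; Bourgain [2]; Wierdl [21]).
* The sequence $(t_m)$ has a limiting distribution $\kappa$ in $\mathbb Z_p$, absolutely continuous with respect to Haar measure. For primes, $\kappa$ is uniform on $\mathbb Z_p^\times$. For polynomials, $\kappa$ is the image of Haar measure under $P$, and $P$ is locally a similarity away from the finitely many zeros of $P'$.

Fix $k$ and write $q=q_k$. For $t=n+qi$ with $0\le n<q$, put
$$z_t=e(T^t\chi),\qquad \mathcal G_t=\mathcal P_q(u^{tw}W_n).$$
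We have $T^t\chi=g^i(u^q)\,u^{tw}W_n$, so Lemma 4 gives
$$\big|\mathbb E[z_t\mid\mathcal G_t](x)\big|\le b_k(t,\sigma^{tw}x).$$
Suppose $t'>t$ and $t'\equiv t\pmod q$. Since $w\succ0$, we have $\mathcal G_t\subset\mathcal G_{t'}$, and $z_t$ is $\mathcal G_{t'}$-measurable. So within each residue class, the variables $z_t-\mathbb E[z_t\mid\mathcal G_t]$ are bounded martingale differences. The strong law for such sequences, applied in each of the $q$ classes, gives almost surely
$$\limsup_N\Big|\frac1N\sum_{m\le N}z_{t_m}(x)\Big|\le\lim_N\frac1N\sum_{m\le N}b_k(t_m,\sigma^{t_mw}x).$$
The limit on the right exists by the first fact, applied to $(n,x)\mapsto(n+1,\sigma^wx)$ on $\mathbb Z/q\times X$. Its $\mu$-integral is $\int b_k\,d(\kappa\times\mu)$. This tends to $0$ as $k\to\infty$, by Proposition 7 and the second fact.

So the left side vanishes almost everywhere. Since $M$ is countable, Weyl's criterion proves (b). ∎

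**Proof of (c).** Let $(Y,\nu)$ be the system, and let $C$ be a $p\Lambda$-invariant set with $0<\nu(C)<1$. The translates of $Y\setminus C$ cover $Y$ up to a null set, and the Pinsker algebra is a proper invariant $\sigma$-algebra. So some measurable $G\subset Y\setminus C$ lies outside the Pinsker algebra. The law $\mu'$ of the process $x_j=1_G(j\cdot y)$ then has positive entropy.

This process vanishes on any given coset of $p\Lambda$ with probability at least $\nu(C)$. Since $F^p=\sum c_s\sigma^{ps}$, the restriction of $F^{pn}x$ to $p\Lambda$ is a linear function of the restriction of $x$ to one such coset. So $F^{pn}\mu'$ gives mass at least $\nu(C)$ to the closed Haar-null set $\{x:x|_{p\Lambda}=0\}$. Every limit point of the Cesàro means gives this set mass at least $\nu(C)/p$. ∎

## 5. Two algebraic lemmas

In this section $p^\ell A=0$ and $F$ is an abelian automaton. Let $\mathcal O$ be the localization of $R$ at the prime ideal $pR$. It is a discrete valuation ring with residue field $K=\mathbb F_p(u_1,\dots,u_D)$. A finite direct sum of modules $R/p^i$, such as $M$, embeds in its localization, which has finite length over $\mathcal O$. We also use that $f\equiv f'\pmod p$ implies $f^{p^{\ell-1}}\equiv f'^{\,p^{\ell-1}}\pmod{p^\ell}$.

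**Lemma 8.**

(i) *There is a monic $P\in R[z]$ with $P(u^q,T^q)=0$ for every $q=p^k$, $k\geq0$.*

(ii) *After replacing $F$ by a suitable power, the following holds. For every $r\ge0$ and every power $Q$ of $p$, there are $g\in R$ with leading term $1$, and $\theta_a\in R[z]$ for $a\in B_Q$, such that for every $q=p^k$,*
$$g(u^{qQ})\,T^{qr}=\sum_{a\in B_Q}u^{qa}\,\theta_a(u^{qQ},T^{qQ}).\tag{11}$$

*Proof.* (i) By Cayley–Hamilton, $P_0(u,T)=0$ for some monic $P_0\in R[z]$. Since $P_0(u^q,z^q)\equiv P_0^q\pmod p$, we can take $P=P_0^\ell$.

(ii) The ring $\mathcal R=R[z]/(p^\ell,P)$ is free of finite rank over $R/p^\ell$. In its localization, the decreasing chain of subalgebras $\mathcal O[z^{p^k}]$ stabilizes, say from $p^k=t$ on. Hence $z^{tr}\in\mathcal O[z^{tQ}]$ for all $r$ and $Q$. So in $\mathcal R$ we have $g_0z^{tr}\in R[z^{tQ}]$ for some $g_0\in R\setminus pR$.

Multiplying $g_0$ by a monomial and an integer, we may assume that $g_0\equiv g_1\pmod p$, where $g_1$ has leading term $1$. Put $g=g_1^{p^{\ell-1}}$. Then $g(u^Q)\equiv g_0^{Qp^{\ell-1}}\pmod{p^\ell}$, so $g(u^Q)z^{tr}\in R[z^{tQ}]$. Sorting the exponents of $u$ modulo $Q$ gives
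$$g(u^Q)z^{tr}=\sum_{a\in B_Q}u^a\theta_a(u^Q,z^{tQ})\quad\text{in }\mathcal R.$$
By (i) we may substitute $(u^q,T^q)$ for $(u,z)$. This gives (11) for $F^t$. ∎

**Lemma 9.** *Let $F$ be soliton-free and $\chi\ne0$. There is $\lambda\in\overline K^{\times}$, integral over $\mathbb F_p[u^{\pm1}]$, such that:*

* *$\lambda^n\ne u^v$ for all $n\ge1$ and $v\in\mathbb Z^D$;*
* *if $\theta\in R[z]$ and $\theta(u,T)\chi=0$, then $\theta(u,\lambda)=0$.*

*Proof.* The automata $F$ and $F^n-\sigma^v$ are injective on finitely supported configurations. By the Garden of Eden theorem [14] they are surjective, so $T$ and $T^n-u^v$ are injective on $M$. They are therefore bijective on the nonzero finite-length module $\mathcal O[T]\chi\cong\mathcal O[z]/I$, where $I$ is the annihilator of $\chi$.

Thus $z$ and all $z^n-u^v$ are units of $\mathcal O[z]/I$. Let $\lambda$ be the image of $z$ in a residue field of this ring. That field is a finite extension of $K$, and $\lambda$ is integral because $P(u,\lambda)=0$. ∎

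## 6. Invariant measures and the proof of Theorem 2

Now $A$ is arbitrary. The automaton $F$ is the product of its restrictions to the primary components $A_p^{\mathbb Z^D}$. If $F$ is soliton-free, so are these restrictions and their powers.

Let $\mu$ be shift-invariant. A *limit measure* is a weak limit of averages of $F^n\mu$ over intervals whose lengths tend to infinity. Limit measures are *invariant*, by which we mean invariant under $F$ and all shifts.

**Lemma 10.** *$F$ randomizes $\mu$ if and only if every limit measure is Haar.*

*Proof.* Necessity is clear. For sufficiency, let $\chi\ne0$ and $\Phi=\big|N^{-D}\sum_{v\in B_N}e(u^v\chi)\big|$. By shift invariance, $|\hat\mu(T^n\chi)|\le\int\Phi\,dF^n\mu$. The function $\Phi$ is continuous, and its Haar integral is at most $N^{-D/2}$, because the characters $u^v\chi$ are distinct. Average over long intervals of $n$, then let $N\to\infty$. ∎

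We will twice use a standard inequality for mutual information: if $Y_1,\dots,Y_n$ are independent, then
$$\sum_iI(Y_i;Z)\le I(Y_1,\dots,Y_n;Z).\tag{12}$$

**Lemma 11.** *Let $F$ be soliton-free. An invariant measure $\nu$ whose projection to each $A_p^{\mathbb Z^D}$ is Haar is itself Haar.*

*Proof.* Write $A=A_p\oplus A'$. By induction on the number of primes, the projection of $\nu$ to $A'^{\,\mathbb Z^D}$ is Haar. It suffices to show that any character $\xi$ of $A_p^{\mathbb Z^D}$ and any character $\xi'$ of $A'^{\,\mathbb Z^D}$ are independent under $\nu$.

*Claim. For every $J$ there is a power $q$ of $p$ such that the characters $u^{qj}T^{qi}\xi'$, for $j\in\mathbb Z^D$ and $0\le i<J$, are independent under Haar measure.*

Suppose not. Then for each $q$ there is a relation $\theta(u^q,T^q)\xi'=0$, with $\deg_z\theta<J$, in which some coefficient of $\theta$ does not annihilate $\xi'$. Let $c$ be the greatest common divisor of the coefficients. Then $c\xi'\neq0$, so it has a multiple $\zeta$ of prime order $p'\ne p$. The polynomial $\theta_q=\theta/c$ is nonzero modulo $p'$, and $\theta_q(u^q,T^q)\zeta=0$.

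The same $\zeta$ occurs for infinitely many $q$. Let $\lambda$ be given by Lemma 9 for $\zeta$, in characteristic $p'$, so that $\theta_q(u^q,\lambda^q)=0$ for these $q$. Let $\Theta$ be the minimal polynomial of $\lambda$ over $\overline{\mathbb F}_{p'}(u)$. By integrality, $\Theta\in\overline{\mathbb F}_{p'}[u^{\pm1}][z]$. Let $\Gamma\subset\mathbb Z^{D+1}$ be the group generated by the differences of its exponent vectors.

Multiplying the $D+1$ variables by $q$-th roots of unity fixes $\theta_q(u^q,z^q)$. So these substitutions permute, up to scalars, its fewer than $qJ$ irreducible factors over $\overline{\mathbb F}_{p'}(u)$. One of the factors is $\Theta$. A tuple $\omega$ of roots of unity fixes $\Theta$ up to a scalar exactly when $\omega^\gamma=1$ for all $\gamma\in\Gamma$. The orbit of $\Theta$ therefore has size
$$|\Gamma/(\Gamma\cap q\mathbb Z^{D+1})|\ge c_\Gamma\, q^{\operatorname{rank}\Gamma},$$
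with $c_\Gamma>0$ independent of $q$. Hence $\operatorname{rank}\Gamma\le1$.

So $\Theta$ is a monomial times a polynomial in a single monomial $u^vz^n$. Since $\Theta$ has a nonzero root, $n\neq0$. Then $u^v\lambda^n\in\overline{\mathbb F}_{p'}^{\times}$ is a root of unity, contradicting Lemma 9. This proves the claim.

Take $q$ as in the claim, and let $Z=(u^{qj}T^{qi}\xi)_{j\in B_N,\,i<J}$. Let $d=\deg P$, with $P$ from Lemma 8(i) for $A_p$. Then $Z$ is determined by the $u^{qj}T^{qi}\xi$ with $i<d$ and $j$ within a bounded distance of $B_N$. By invariance and (12),
$$JN^D\,I(\xi';\xi)\le\sum_{j\in B_N,\ i<J}I(u^{qj}T^{qi}\xi';Z)\le H(Z)\le(d\log|A|+o(1))N^D .$$
Letting $N\to\infty$ and then $J\to\infty$ gives $I(\xi';\xi)=0$. ∎

**Lemma 12.** *Let $p^\ell A=0$ and $T=f(u)$, where $f\in R$ has at least two coefficients prime to $p$. If $\nu$ is invariant and $\hat\nu$ vanishes on all characters of order $p$, then $\nu$ is Haar.*

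*Proof.* Entropies and biases here refer to $\nu$. Let $\chi\ne0$, and let $\chi'=p^i\chi$ have order $p$. Every nontrivial $\mathbb F_p$-combination of the $u^v\chi'$ has order $p$, so these variables are independent and uniform. With $Y=(u^v\chi)_{v\in B_q}$, (12) and (1) give
$$q^D\,I(\chi';\mathcal P_q(\chi))\le I(Y;\mathcal P_q(Y))=H(Y)-q^Dh_1(\chi)=o(q^D).$$
By (3), $\beta(\chi'\mid\mathcal P_q(\chi))\to0$ in $L^2$ as $q\to\infty$.

A random variable $\omega$ of modulus one satisfies $1-|\mathbb E\omega^m|\le m^2(1-|\mathbb E\omega|)$. To see this, rotate so that $\mathbb E\omega\ge0$, and use $1-\cos mt\le m^2(1-\cos t)$. Applying this conditionally, with $m=p^i$, gives
$$\beta_q(\chi)\le1-p^{-2i}+\beta(\chi'\mid\mathcal P_q(\chi)).\tag{13}$$

Fix $J$. Choose a power $Q_0$ of $p$ modulo which the exponents of $f$ are distinct. Put $r=1+Q_0+\dots+Q_0^{J-1}$ and $g=f^{rp^{\ell-1}}$. Modulo $p$, the polynomial $f^r\equiv\prod_{m<J}f(u^{Q_0^m})$ has at least $2^J$ terms. So $g=\sum g_su^s$ has at least $J$ coefficients prime to $p$. Also $g^q\equiv g(u^q)\pmod{p^\ell}$ for every power $q$ of $p$, so invariance gives $\hat\nu(\chi)=\hat\nu(g(u^q)\chi)$.

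Choose a power $Q$ of $p$ modulo which the exponents of $g$ are distinct. By (5),
$$|\hat\nu(\chi)|\le\int\prod_{s:\,p\nmid g_s}\beta_{qQ}(\chi)\circ\sigma^{qs}\,d\nu+\sqrt{2Q^D\big(h_{qQ}(\chi)-h_q(\chi)\big)} .$$
Let $q\to\infty$ through powers of $p$. The last term tends to zero, because $h_q(\chi)$ is nondecreasing and bounded along these powers. By (13), $|\hat\nu(\chi)|\le(1-p^{-2i})^J$. Since $J$ is arbitrary, $\hat\nu(\chi)=0$. ∎

**Proof of Theorem 2.** Write $T=f(u)$. The automaton is soliton-free. Indeed, every nonzero finitely supported configuration has a multiple of prime order $p$, and both $f$ and $f^n-u^v$ are nonzero in the domain $\mathbb F_p[u^{\pm1}]$.

If $\chi$ has order $p$, the map $x\mapsto(\chi(\sigma^jx))_j$ intertwines $F$ with its reduction modulo $p$ on $\mathbb F_p^{\mathbb Z^D}$. By Theorem 1(a), every limit measure $\nu$ has $\hat\nu(\chi)=0$. Lemmas 12, 11 and 10 now show that $F$ randomizes $\mu$.

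Finally, a measure of completely positive entropy is mixing [23], and each of its nontrivial factors has positive entropy. So it satisfies the hypothesis unless some $\chi\neq0$ is almost surely constant, that is, unless it is carried by a coset of a proper closed subgroup. In that case every $f^n\chi$ is almost surely constant, and $\mu$ is not randomized. ∎

## 7. Proof of Theorem 3

The primary projections of $\mu$ are mixing and nondegenerate. By Lemmas 10 and 11 we may therefore assume that $p^\ell A=0$. Since $T$ is injective, it suffices to treat a power of $F$. So we may assume that both parts of Lemma 8 hold for $F$ itself. Put $d=\deg P$, and fix $\chi\ne0$.

### Step 1. Products of many biases are small

*For every $\varepsilon>0$ there is $J$ with the following property. If $\eta_1,\dots,\eta_J$ are nonzero characters with distinct leading positions, then $\int\prod_i\beta_q(\eta_i)\,d\mu\le\varepsilon$ for every $q$.*

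For a nonzero character $\alpha$ of $A$, let $\psi_\alpha$ be the bias of $\alpha(x_0)$ given $(x_j)_{j\prec0}$. By nondegeneracy there is $c>0$ such that each set $G_\alpha=\{\psi_\alpha\le1-c\}$ has measure at least $c$.

Let $\eta_i$ have leading position $v_i$, with coefficient $\alpha_i$ there. Put $G_i=\sigma^{-v_i}G_{\alpha_i}$ and $y_i=\mu(G_i\mid\mathcal P_q(\eta_i))$. The $\sigma$-algebra generated by $(x_j)_{j\prec v_i}$ contains $\mathcal P_q(\eta_i)$, and given it, $\eta_i$ has bias $\psi_{\alpha_i}\circ\sigma^{v_i}$. So (2) gives
$$\beta_q(\eta_i)\le1-cy_i .$$

By mixing, $\sum_i1_{G_i}$ has variance $o(J^2)$, uniformly in the $\alpha_i$ and the distinct $v_i$. So it is at least $cJ/2$ outside a set of measure $o(1)$. Also $\mu(G_i\cap\{y_i<J^{-1/2}\})\le J^{-1/2}$. By Markov's inequality, at most $cJ/4$ of these last events occur, outside a set of measure $4/(c\sqrt J)$.

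Off the two exceptional sets we have $\sum_i y_i\ge c\sqrt J/4$, so the product of the biases is at most $\exp(-c^2\sqrt J/4)$. This proves the assertion.

### Step 2. The sum in (11) can have many nonzero terms

Take $\lambda$ from Lemma 9 and put $L=K(\lambda)$. Applying (11) with $q=1$ to $\chi$ gives
$$g^Q\lambda^r=\sum_{a\in B_Q}u^a\theta_a(u,\lambda)^Q\quad\text{in }L.\tag{14}$$
So $L=KL^Q$, where $L^Q$ is the field of $Q$-th powers. Since $[L:L^Q]=[K:K^Q]=Q^D$, we obtain
$$L=\bigoplus_{a\in(\mathbb Z/Q)^D}u^aL^Q .$$
Let $N_Q(y)$ be the number of nonzero components of $y\in L$ in this decomposition. By (14), $N_Q(\lambda^r)$ is the number of $a$ with $\theta_a(u,\lambda)\ne0$. We claim that
$$\sup_{r,Q}N_Q(\lambda^r)=\infty .$$

The decompositions refine one another as $Q$ grows. If $N_Q(\lambda)$ is unbounded, we are done. Otherwise there is $Q_0\ge p$ such that $\lambda$ has the same nonzero components $\lambda_1,\dots,\lambda_m$ for all $Q\ge Q_0$.

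Suppose $m=1$. Then the class of $\lambda$ in $L^\times/\langle u_1,\dots,u_D\rangle$ is divisible by every power of $p$. The group $L^\times$ is the product of a finite group and a free abelian group, because the divisor map on a normal projective model of $L$ has finite kernel and free image. Its quotient by a finitely generated subgroup has the same form. So the class of $\lambda$ has finite order, contradicting Lemma 9.

Hence $m\ge2$. Take $Q=Q_0^n$ and $r=1+Q_0+\dots+Q_0^{n-1}$. Then
$$\lambda^r=\sum_{i_0,\dots,i_{n-1}}\lambda_{i_0}\lambda_{i_1}^{Q_0}\cdots\lambda_{i_{n-1}}^{Q_0^{n-1}}.$$
Write $\lambda_i\in u^{a_i}L^Q$. The $a_i$ are distinct modulo $Q_0$, so the sums $\sum_ja_{i_j}Q_0^j$ are distinct modulo $Q$. Thus $N_Q(\lambda^r)=m^n$, which proves the claim.

### Step 3. Few terms share a leading position

Let $q$ be a power of $p$, let $n\ge0$, and put
$$\zeta_a=\theta_a(u^{qQ},T^{qQ})T^n\chi,\qquad\eta_a=u^{qa}\zeta_a\qquad(a\in B_Q).$$
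By Lemma 9, $\eta_a\neq0$ whenever $\theta_a(u,\lambda)\ne0$. We claim that at most $C=d\ell\log_2p$ of the nonzero $\eta_a$ can have the same leading position.

Suppose $m$ of them do. The corresponding $\zeta_a$ have leading positions that are distinct modulo $qQ$. So the $mN^D$ characters $u^{qQj}\zeta_a$, $j\in B_N$, have distinct leading positions, and hence $2^{mN^D}$ distinct subset sums.

By Lemma 8(i), these sums lie in the group generated by the $u^{qQj}T^{n+qQi}\chi$, with $i<d$ and $j$ within a bounded distance of $B_N$. This group has at most $p^{\ell d(1+o(1))N^D}$ elements. Letting $N\to\infty$ gives $m\le C$.

### Step 4. Averaging over scales

Given $\varepsilon$, take $J$ from Step 1. By Step 2, fix $r$ and $Q$ with $N_Q(\lambda^r)\ge CJ$. Put
$$q_k=Q^k,\qquad V_k=(T^{n+q_ki}\chi)_{0\le i<d},\qquad a_k(n)=h_{q_k}(V_k)\in[0,d\ell\log p].$$
By Lemma 8(i), every character $\theta(u^{q_{k+1}},T^{q_{k+1}})T^n\chi$, with $\theta\in R[z]$, is an integer combination of components of the $u^{q_{k+1}j}V_{k+1}$.

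Apply (11) with each of the exponents $0,\dots,d-1$ in place of $r$, and let $g_*$ be the product of the resulting polynomials $g$. Then $g_*(u^{q_{k+1}})V_k$ is a function of finitely many $u^{q_kj}V_{k+1}$. By Lemma 4,
$$a_k(n)\le h_{q_k}(V_{k+1})\le h_{q_{k+1}}(V_{k+1})=a_{k+1}(n).\tag{15}$$

Now use (11) with our fixed $r$ and with $q=q_k$. It reads
$$g(u^{q_{k+1}})\,T^{n+q_kr}\chi=\sum_a\eta_a .$$
By Step 3, at least $J$ of the $\eta_a$ are nonzero with distinct leading positions. Apply Lemma 4, then (5) with $Y=V_{k+1}$, and then Step 1 and (15):
$$|\hat\mu(T^{n+q_kr}\chi)|\le\int\beta_{q_{k+1}}\Big(\sum_a\eta_a\Big)d\mu\le\varepsilon+\sqrt{2Q^D\big(a_{k+1}(n)-a_k(n)\big)} .$$
The differences telescope. By Cauchy–Schwarz, for every $n$ and every $k_1\geq1$,
$$\frac1{k_1}\sum_{k<k_1}|\hat\mu(T^{n+q_kr}\chi)|\le\varepsilon+\sqrt{2Q^Dd\ell\log p/k_1}.$$
Choose $k_1$ so that the right side is at most $2\varepsilon$, and average over $n$ in an interval of length $N$. Each translation by $q_kr$ changes the average by $O(1/N)$, uniformly in the interval. Hence
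$$\sup_{n_0}\frac1N\sum_{n_0\le n<n_0+N}|\hat\mu(T^n\chi)|\le2\varepsilon+O(1/N).$$
This proves Theorem 3. ∎

## 8. Remarks

The convergence statements also hold for the affine automata $x\mapsto Fx+y$, with $y$ constant. Passing to such a map multiplies each $e(T^n\chi)$ by a deterministic constant of modulus one. This affects neither $|\hat\mu(T^n\chi)|$ nor the proof of Theorem 1(b).

Positive entropy cannot simply be dropped, as the point mass at $0$ shows, although some zero-entropy measures do converge to Haar measure in density [17]. I do not know whether mixing in Theorem 3 can be weakened to ergodicity of every nontrivial shift, or whether Theorem 1(b) holds in that generality.
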